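\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\drop}{\operatorname{drop}}
\newcommand{\Et}{\widetilde{E}}
\newcommand{\ct}{\tilde{c}}

\begin{document}

\title{Embedded and escaping geodesics in complete planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete Riemannian plane of total curvature less than $2\pi$ contains uncountably many properly embedded geodesic lines of Morse index at most one. Neither a sign condition on the curvature nor an asymptotic expansion of the metric is needed, and the threshold $2\pi$ is sharp. When the total curvature is positive, the ends of the line can be any pair of antipodal points at infinity. We then prove that every complete plane, with no hypothesis at all, contains infinitely many escaping geodesics. This answers a question asked by Bangert in 1981.
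\end{abstract}

\maketitle

\section{Introduction}

Since the work of Birkhoff \cite{Bir17}, mountain-pass arguments have been the main source of geodesics on surfaces where there is nothing to minimize. On a \textsl{complete plane}, that is, $\R^2$ with a smooth complete metric, the natural objects to look for are the \textsl{escaping} geodesics, which are the proper geodesic maps defined on $\R$. The injective ones among them are the \textsl{embedded geodesic lines}. Cohn-Vossen \cite{CV36} asked whether such a line always exists, and showed that none can be length-minimizing if the total curvature is positive. Bangert \cite{Ban81a} proved that there is always at least one.

Carlotto and De Lellis \cite{CDL19} brought min-max methods to this problem. They found uncountably many embedded geodesic lines of Morse index at most one, one for each pair of opposite directions at infinity, under two assumptions: the curvature is non-negative, and the metric converges to that of a cone in $C^2$ at a polynomial rate. Liu, Zhang and Zhou \cite{LZZ25} treated asymptotically conical manifolds of any dimension with no sign condition. They exclude a sequence of opening angles, require the exponential maps to be proper, and do not assert embeddedness. In the opposite direction, Bangert and Suhr \cite{BS22} built a complete plane of total curvature $2\pi$ with exactly two embedded geodesic lines. They asked \cite[Question 4.4]{BS22} whether the construction of \cite{CDL19} extends to all planes of total curvature in $(0,2\pi)$. Our first result shows that its conclusions hold in the whole range left open by their example.

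\begin{thm}\label{thm:lines}
Let $(S,g)$ be a complete plane whose total curvature $\kappa=\int_S K$ exists and lies in $[-\infty,2\pi)$. Then $S$ contains uncountably many properly embedded geodesic lines of Morse index at most one. The index equals one if $K>0$.

If $\kappa>0$, then for any two rays $\sigma_-,\sigma_+$ representing antipodal points of the ideal boundary there is such a line $\Gamma$ with $d(\Gamma(\pm s),\sigma_\pm(s))=o(s)$ as $s\to+\infty$.
\end{thm}

\begin{rmk}
The surfaces of \cite{CDL19} are planes with $0\le\kappa<2\pi$. The substance of Theorem \ref{thm:lines} is the range $0<\kappa<2\pi$. For $\kappa<0$ uncountably many minimizing lines were known to exist \cite[Theorem 4.3]{BS22}, and the case $\kappa=0$ follows quickly from a theorem of Shioya. If $\kappa$ exists and $S$ has no simple closed geodesic, an embedded line passes through every point \cite{Ban81a,Ban81b}, but this gives no control of the index or of the ends. We allow closed geodesics. See also \cite[Proposition 6.1]{BL03} for the existence of one distinguished line.
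\end{rmk}

At the end of \cite{Ban81a}, Bangert asked whether the number of escaping geodesics is infinite on every complete plane. The theorem of \cite{CDL19} was offered as a step towards this question, which to our knowledge has remained open. We answer it in full.

\begin{thm}\label{thm:bangert}
Every complete plane contains infinitely many geometrically distinct escaping geodesics.
\end{thm}

By the example of \cite{BS22}, these geodesics cannot be required to be embedded. We do not address the conjecture, stated there, that two embedded lines always exist.

Let us outline the proofs. For Theorem \ref{thm:lines} we join two distant antipodal points, as in \cite{CDL19}, and use the Gauss--Bonnet theorem to keep the segments from drifting away. The segment we select is the \textsl{shortest} embedded geodesic that meets a fixed compact core. The curve shortening flow bounds its index and its length (Section \ref{sec:segments}). The length bound is sharp up to an additive constant, and this replaces the sign and decay assumptions when we pass to the limit (Section \ref{sec:lines}).

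For Theorem \ref{thm:bangert} we assume that there are finitely many escaping geodesics. The geodesic flow is then recurrent, and this yields a simple closed geodesic bounding an innermost disc $D$ (Section \ref{sec:disc}). We sweep curves across $D$ while making them wind many times outside it. Two cases arise (Section \ref{sec:bangert}). If the exterior of $D$ has a shortest non-contractible loop, recurrence forces a gap in a family of minimizing geodesics, and the gap gives barriers which hold the windings in place. If it has none, arcs with many windings travel far out and come back, and we use them to join two passages through $D$. The first mechanism is inspired by Mather's connecting orbits \cite{Mat93}. The second is inspired by the multibump solutions of S\'er\'e \cite{Ser92} and Coti Zelati--Rabinowitz \cite{CZR91}, which also start from a finiteness assumption. A point common to both cases is that windings must not be undone inside $D$. This is where the choice of an innermost disc matters (Appendix \ref{app}).

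\section{Setting and preliminaries}\label{sec:setup}

\subsection{Conventions}
Geodesics have unit speed and are counted by their images. We write $L$ for length and $d$ for distance. A \textsl{ray} is a minimizing half-geodesic. We often use the following fact: two minimizing geodesics leaving a point in different directions can meet again only at a common endpoint. The index of a complete geodesic is the supremum of the indices of its compact subarcs with fixed endpoints. The letter $C$ denotes constants that may change from line to line.

\subsection{Planes of finite total curvature}\label{subs:cone}
Suppose $0<\kappa<2\pi$, so that $K$ is integrable, and fix $o\in S$. Two rays from $o$ divide $S$ into two closed sectors. If a sector $V$ has angle $\theta$ at $o$, set $\Phi(V)=\theta-\int_V K$.

We recall the following from \cite[Chapter 3, in particular Theorem 3.7.2]{SST03}. The ideal boundary $S(\infty)$, whose points are classes of rays, is a circle of length $2\pi-\kappa$. Every class contains a ray from $o$, and $\Phi(V)$ is the length of the arc of $S(\infty)$ corresponding to $V$. As $t\to\infty$, the pointed spaces $(S,o,t^{-1}d)$ converge in the Gromov--Hausdorff sense to the flat cone over $S(\infty)$, and each ray converges to the generatrix that it represents.

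Two rays $\sigma_\pm$ from $o$ are \textsl{antipodal} if both sectors have $\Phi=\Phi_0:=\pi-\kappa/2\in(0,\pi)$. The intrinsic distance of either sector then satisfies
\begin{equation}\label{eq:cone}
d_V(\sigma_-(t),\sigma_+(t))=2t\sin(\Phi_0/2)+o(t).
\end{equation}
Indeed, the lower bound holds for $d$. For the upper bound, join both points by minimizing segments to the point at distance $t\cos(\Phi_0/2)$ on a ray bisecting $V$. For large $t$ these segments lie in $V$, as one sees in the limit cone.

\begin{lem}\label{lem:angle}
If two rays $\sigma,\sigma'$ from $o$ represent different points of $S(\infty)$, there are $\eps>0$ and $C$ such that $d(\sigma'(s),\sigma(t))\ge t-(1-\eps)s-C$ for all large $s,t$.
\end{lem}

\begin{proof}
Let $\Phi>0$ be the smaller of the two values $\Phi(V)$. Take a closed ball $B$ about $o$ with $\int_{S\setminus B}|K|<\Phi/2$, and a minimizing segment from $\sigma'(s)$ to $\sigma(t)$. If it meets $B$, its length is at least $s+t-C$. Otherwise it cuts off from one sector $V$ a triangle containing $V\cap B$. By Gauss--Bonnet the angle of this triangle at $\sigma'(s)$ is at most $\pi-\Phi/2$. So in this case $\partial_s d(\sigma'(s),\sigma(t))\ge-\cos(\Phi/2)$, wherever the derivative exists. Now integrate in $s$, starting from the last value at which the first case occurs, or from a fixed value if there is none.
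\end{proof}

\subsection{The curve shortening flow}
On a closed oriented surface, an embedded closed curve stays embedded under the curve shortening flow. It either shrinks to a point in finite time, or exists forever and converges smoothly, along a sequence of times, to a simple closed geodesic \cite{Gra89}. On compact time intervals the flow depends continuously on the initial curve. The number of intersections with a different simple closed geodesic does not increase, and it drops whenever a tangency occurs \cite{Ang91}.

\section{Min-max segments in a geodesic bigon}\label{sec:segments}

Let $\Omega$ be a closed disc in a Riemannian surface, bounded by two geodesic segments $\gamma_1,\gamma_2$ from $p$ to $q$, with both interior angles in $(0,\pi)$. Assume that the metric is flat near $p$ and $q$. A smooth embedded arc from $p$ to $q$ is \textsl{admissible} if:
\begin{itemize}
\item it lies in the interior of $\Omega$, apart from its ends;
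\item it is transverse to $\gamma_1$ and $\gamma_2$ at its ends;
\item its continuation by the point reflections at $p$ and $q$ is smooth.
\end{itemize}

\begin{prop}\label{prop:segment}
Let $Z$ be a compact connected subset of the interior of $\Omega$. Suppose that for some numbers $\Lambda_0,\Lambda_1$:
\begin{enumerate}[\rm(i)]
\item every arc in $\Omega$ from $p$ to $q$ that meets $Z$ has length at least $\Lambda_0$;
\item every embedded geodesic in $\Omega$ from $p$ to $q$ that misses $Z$ has length less than $\Lambda_0$;
\item there is a continuous path of admissible arcs of length at most $\Lambda_1$, whose first and last members have length less than $\Lambda_0$ and pass on different sides of $Z$.
\end{enumerate}
Then $\Omega$ contains an embedded geodesic from $p$ to $q$ that meets $Z$, has length at most $\Lambda_1$ and has index at most one.
\end{prop}

\begin{proof}
We first define a flow of admissible arcs. Join two copies of $\Omega$ at $p$ and at $q$, placing them in opposite sectors of two small flat discs, and thicken the result slightly. This gives an annulus with an isometric involution whose fixed points are $p$ and $q$. We regard it as part of a closed surface.

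An admissible arc and its copy form a smooth embedded closed curve. Its evolution is symmetric, so it keeps passing through $p$ and $q$. The doubles of $\gamma_1$ and $\gamma_2$ are closed geodesics, which the curve meets only at $p$ and $q$, transversally. This therefore remains true at all times. Hence admissible arcs stay admissible, flow forever, and subconverge to embedded geodesics from $p$ to $q$ in $\Omega$. For the same reason, an arc that meets an admissible geodesic only at its ends, transversally, stays on one side of it.

Say that an admissible arc has \textsl{type $j$} if at some time its evolution has length less than $\Lambda_0$ and passes between $Z$ and $\gamma_j$. By (i), this property persists at later times. So the two types are disjoint, and they are open conditions.

Let $\Lambda$ be the infimum of the lengths of the embedded geodesics in $\Omega$ from $p$ to $q$ that meet $Z$, with $\Lambda=\infty$ if there are none. By (ii), each admissible arc of length less than $\Lambda$ has a type. Consequently
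\begin{equation}\label{eq:nopath}
\text{no path of admissible arcs shorter than $\Lambda$ joins the two types.}
\end{equation}
By (iii) we get $\Lambda\le\Lambda_1$. The infimum is attained by a geodesic $\gamma$. Indeed, a limit of embedded geodesics has no transverse self-intersection, and a geodesic in $\Omega$ cannot run through a corner.

Suppose that $\gamma$ has index at least two. Let $\phi_1>0$ and $\phi_2$ be the first two Dirichlet eigenfunctions of its Jacobi operator. Near the ends, where $K=0$, they are sine functions. So for small $\eps$ the normal graphs of
\[
\eps(\phi_1\cos s+\phi_2\sin s),\qquad 0\le s\le\pi,
\]
are admissible, and they are shorter than $\Lambda$. The first and the last lie on opposite sides of $\gamma$, and remain there under the flow. Since $\gamma$ meets $Z$, they have different types. This contradicts \eqref{eq:nopath}.
\end{proof}

\section{From segments to embedded lines}\label{sec:lines}

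\begin{prop}\label{prop:line}
Let $0<\kappa<2\pi$ and let $\sigma_\pm$ be antipodal rays from $o$. There is a properly embedded geodesic line $\Gamma$ of index at most one with $d(\Gamma(\pm s),\sigma_\pm(s))=o(s)$.
\end{prop}

\begin{proof}
Let $V_1,V_2$ be the two sectors, and set $p=\sigma_-(t)$, $q=\sigma_+(t)$. Let $\gamma_j$ be a shortest path from $p$ to $q$ in $V_j$, of length $f_j(t)$. By \eqref{eq:cone} there is $\eps>0$ with $f_j(t)\le(2-2\eps)t$ for large $t$. So $\gamma_j$ stays at distance at least $\eps t$ from $o$. It is a geodesic and meets the rays only at its ends. The bigons $\Omega_t$ bounded by $\gamma_1$ and $\gamma_2$ eventually contain any given compact set.

\medskip
\textbf{Key claim 1:} along some sequence $t\to\infty$, both angles of $\Omega_t$ are less than $\pi$.

Let $\psi_j,\psi_j'$ be the angles at $p,q$ of the triangle that $\gamma_j$ cuts off from $V_j$. Gauss--Bonnet gives $\psi_j+\psi_j'=\pi-\Phi_0+o(1)$. By the first variation formula, for almost every $t$,
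\[
f_j'(t)=\cos\psi_j+\cos\psi_j'=2\sin(\Phi_0/2)\cos\frac{\psi_j-\psi_j'}{2}+o(1).
\]
On the other hand $(f_1+f_2)(t)/t\to4\sin(\Phi_0/2)$. Hence there is a sequence along which $\psi_j-\psi_j'\to0$ for both $j$. Along it, the angles $\psi_1+\psi_2$ and $\psi_1'+\psi_2'$ tend to $\pi-\Phi_0$. This proves the claim.

\medskip
From now on $t$ belongs to this sequence. Choose $\eta>0$ small, with $2-2\eps<(2-\eps)\cos\eta$, and a closed ball $Z$ about $o$ with $\int_{S\setminus Z}|K|<\eta/2$.

In geodesic polar coordinates at $p$ and $q$, we use a radial cutoff to replace $g$ by the flat metric in two tiny balls. Radial curves remain geodesics, so $\gamma_1$ and $\gamma_2$ do. As the balls shrink, the new metrics converge uniformly to $g$ and have bounded curvature. We may thus assume that lengths up to $3t$ change by less than $1$, and that $\int_{S\setminus Z}|K|<\eta$ for the new metric.

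\medskip
\textbf{Key claim 2:} an embedded geodesic $\gamma$ in $\Omega_t$ from $p$ to $q$ that misses $Z$ has length at most $(2-\eps)t$.

This is the classical comparison of an arc with its chord, cf.\ \cite{AZ67}. We may assume $\gamma\ne\gamma_1,\gamma_2$. Then $\gamma$ and one $\gamma_j$ bound a locally convex bigon $G$ that misses $Z$. A shortest path in $G$ from $p$ to $\gamma(s)$ either coincides with $\gamma|_{[0,s]}$ or bounds with it a bigon in $G$. By Gauss--Bonnet the angles of this last bigon are at most $\eta$. So $s\mapsto d_G(p,\gamma(s))$ has derivative at least $\cos\eta$ almost everywhere. Hence $L(\gamma)\cos\eta\le L(\gamma_j)$, which proves the claim.

\medskip
Every arc from $p$ to $q$ that meets $Z$ has length at least $\Lambda_0:=2t-C_0$, with $C_0$ independent of $t$. So (i) and (ii) of Proposition \ref{prop:segment} hold for large $t$.

For (iii), fix $\rho$ so large that $Z$ lies inside $\Omega_\rho$ and $f_j(\rho)<2\rho-C_0-2$. Sweep out $\Omega_\rho$ once and for all by embedded arcs going from one of its sides to the other. Attach the segments $\sigma_\pm([\rho,t])$ and round off the two corners. This gives (iii) with $\Lambda_1=2t+C$, where $C$ is independent of $t$.

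We obtain embedded geodesics $\Gamma_t$ from $p$ to $q$, of index at most one and length at most $2t+C$, which we parametrize so that $\Gamma_t(0)\in Z$. Each half has length at least $t-C$, hence at most $t+C$. Therefore
\begin{equation}\label{eq:almost}
d(\Gamma_t(\pm s),\sigma_\pm(t))\le t-s+C,
\qquad\text{and so}\qquad d(o,\Gamma_t(\pm s))\ge s-C .
\end{equation}
A subsequence converges to a complete geodesic $\Gamma$ of $g$, which is proper by \eqref{eq:almost}. A transverse self-intersection of $\Gamma$ would persist for $\Gamma_t$, and so would a compact subarc of index two. So $\Gamma$ is embedded and has index at most one.

Finally, suppose that $d(\Gamma(s),\sigma_+(s))$ is not $o(s)$. By the convergence to the cone, there are $s_n\to\infty$ and a ray $\sigma'$ from $o$, not in the class of $\sigma_+$, with $d(\Gamma(s_n),\sigma'(s_n))=o(s_n)$. Then \eqref{eq:almost} gives
\[
\liminf_{t\to\infty}\big(d(\sigma'(s_n),\sigma_+(t))-t\big)\le-s_n+o(s_n),
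\]
which contradicts Lemma \ref{lem:angle}. The other end is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
If $\kappa>0$, apply Proposition \ref{prop:line}. Rays in the same class are at distance $o(s)$ from each other, and rays in different classes are not. So the choice of representatives is irrelevant, and different antipodal pairs give different lines.

Let $\kappa\le0$. Shioya \cite{Shi90} proved that the measure of the set of directions of rays at $p$ tends to $\min\{2\pi-\kappa,2\pi\}$ as $p\to\infty$. At a distant point $p$ this measure exceeds $\pi$. So there are uncountably many directions $v$ such that both $v$ and $-v$ generate rays. The union of two such rays is a properly embedded geodesic line. Its index form is non-negative on the variations vanishing at $p$, so its index is at most one.

If $K>0$, no complete geodesic is stable: test $\int(\dot\phi^2-K\phi^2)$ with $\phi(s)=(1-|s|/R)_+$ for large $R$.
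\end{proof}

\section{Recurrence and an innermost disc}\label{sec:disc}

In this section and the next we assume, for a contradiction, that
\begin{equation}\label{eq:H}\tag{H}
\text{$S$ has only finitely many escaping geodesics.}
\end{equation}
We call a unit vector, or its geodesic, \textsl{recurrent} if it is recurrent for the geodesic flow in both time directions. By Hopf's recurrence theorem \cite{Hop37}, almost every unit vector is either recurrent or tangent to an escaping geodesic. So under \eqref{eq:H} almost every unit vector is recurrent.

\subsection{Closed geodesics}
A \textsl{web} is a non-empty compact connected set $Z$ such that each of its points is interior to a geodesic segment contained in $Z$. The next lemma is a version of an idea used by Bangert \cite{Ban80,Ban81b}.

\begin{lem}\label{lem:web}
Every web $Z$ meets a simple closed geodesic. If $Z$ lies in an open disc $D$ bounded by a simple closed geodesic, the geodesic meeting $Z$ can be found in $D$.
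\end{lem}

\begin{proof}
Take a smooth family of embedded circles $\Gamma_s$, $s\in[0,1]$, with $\Gamma_0$ tiny and $\Gamma_1$ enclosing $Z$. In the second case take them in $D$. Let $\Lambda$ bound their lengths. Regard a large disc, containing these circles and the $\Lambda$-neighbourhood of $Z$, as part of a Riemannian sphere. Run the curve shortening flow, letting each curve carry its inside along. By the strong maximum principle, a curve that is disjoint from $Z$, or from $\partial D$, remains so. Note also that $Z$ lies in no small convex ball, as one sees by looking at its farthest point from the centre.

Let $U_1$ be the set of $s$ for which, at some time, the curve misses $Z$ and has $Z$ inside. Let $U_0$ be the set of $s$ for which, at some time, either the curve misses $Z$ and has $Z$ outside, or its closed inside lies in a small open convex ball. These conditions persist in time. So $U_0\ni0$ and $U_1\ni1$ are disjoint open sets, and some $s$ belongs to neither. The corresponding curve meets $Z$ at all times, so it stays in the $\Lambda$-neighbourhood of $Z$, and it does not shrink to a point. It subconverges to the required geodesic.
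\end{proof}

\begin{prop}\label{prop:inner}
There is a simple closed geodesic $c$, bounding an open disc $D$, such that $c$ is the only recurrent geodesic contained in $\overline D$.
\end{prop}

\begin{proof}
By Fubini's theorem, two recurrent geodesics $\alpha,\beta$ cross transversally at some point $\alpha(0)=\beta(0)$. By recurrence there are $a_-,b_-<-1$ and $a_+,b_+>1$ with $\alpha(a_\pm)\in\beta((-1,1))$ and $\beta(b_\pm)\in\alpha((-1,1))$. Then $\alpha([a_-,a_+])\cup\beta([b_-,b_+])$ is a web. So there is a disc $D_0$ bounded by a simple closed geodesic.

Among such discs contained in $D_0$, choose $D_1$ with area within $\eps$ of the infimum. We claim that, if $\eps$ is small, every simple closed geodesic $c_1\subset D_1$ has length at most $2L(\partial D_1)$. The annulus $A$ between $c_1$ and $\partial D_1$ has area less than $\eps$. Two arcs of $\partial A$ that are close to each other are almost parallel, since they are geodesics and do not cross. Fix $\rho>0$, small in terms of the geometry of $D_0$. If a segment of length $\rho$ normal to $\partial D_1$ stayed in $A$, then $A$ would contain the ball of radius $\rho/10$ about its midpoint. This is impossible for small $\eps$. So each inward normal to $\partial D_1$ hits $\partial A$ within length $\rho$, almost orthogonally. The union of these normal segments is open and closed in $A$. Thus their endpoints cover $c_1$, and the endpoint map is $2$-Lipschitz. This proves the claim.

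The simple closed geodesics in $\overline D_1$ therefore form a compact family. Let $c=\partial D$ be one that encloses the least area. By Lemma \ref{lem:web}, $D$ contains no web.

Let $\gamma\ne c$ be a recurrent geodesic in $\overline D$. It cannot touch $c$. Suppose it has a transverse self-intersection $\gamma(s_1)=\gamma(s_2)$. By recurrence it has another one, $\gamma(s_3)=\gamma(s_4)$, with $s_1<s_2<s_3<s_4$. Then $\gamma([s_1,s_4])$ is a web in $D$, which is impossible.

The closure of $\gamma$ is a web as well, so it must meet $c$. Take a thin collar $\{0\le h\le\eta\}$ of $c$ in Fermi coordinates $(x,h)$, not containing $\gamma(0)$. Inside it $\gamma$ is almost parallel to $c$. Since $\gamma$ comes arbitrarily close to $c$ and is recurrent, it contains a graph $h=f(x)\le\eta$ over an interval $[x_1,x_2]$ longer than $L(c)$, with $f(x_1)=f(x_2)=\eta$. The function $f(x+L(c))-f(x)$ must vanish somewhere. This gives a self-intersection. It is transverse, because $\gamma$ accumulates on $c$ and so is not closed. We have excluded this already.
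\end{proof}

We rescale the metric so that $L(c)=1$. We identify $\overline D$ with the closed unit disc in $\C$ in such a way that $c(x)=e^{2\pi ix}$.

\begin{lem}\label{lem:turn}
For every $\mu<1$ and all sufficiently large $b$, the Euclidean tangent of a geodesic segment of length $b$ in $\overline D$ makes at most $b/\mu$ turns, in absolute value.
\end{lem}

\begin{proof}
The rate of turning is a continuous function on the unit tangent bundle. A sequence of longer and longer counterexamples yields an invariant probability measure, carried by geodesics contained in $\overline D$, for which the mean rate is at least $1/\mu>1$ in absolute value. By Poincar\'e recurrence and Proposition \ref{prop:inner}, this measure is carried by $\pm\dot c$. There the rate is $\pm1$.
\end{proof}

\subsection{The exterior}
Let $E=S\setminus D$ and let $\Et$ be its universal cover. From now on $d$ is the distance in $\Et$. Since the boundary is a geodesic, shortest paths in $\Et$ are geodesics. We identify the boundary $\ct$ with $\R$, so that the generating deck transformation $T$ acts on it by $x\mapsto x+1$.

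Let $\ell\in[0,1]$ be the infimum of the lengths of non-contractible loops in $E$. After a small perturbation, a closed curve can be cut at its double points into simple loops, each of winding number $0$ or $\pm1$. So a closed curve $\gamma$ of winding number $w$ satisfies
\begin{equation}\label{eq:loop}
L(\gamma)\ge\ell|w|.
\end{equation}
If $\ell$ is not attained, the non-contractible loops that meet a given compact set have length bounded away from $\ell$. The same decomposition then gives, for each compact $Q\subset E$, an $\eps>0$ such that
\begin{equation}\label{eq:strict}
\begin{aligned}
L(\gamma)&\ge\ell|w|+\eps&&\text{if $\gamma$ meets $Q$ and $L(\gamma)\ge1$},\\
L(\gamma)&\ge(\ell+\eps)|w|&&\text{if $\gamma\subset Q$}.
\end{aligned}
\end{equation}
For the first inequality, observe that either a non-contractible piece comes within distance $1/2$ of $Q$, or the contractible pieces have total length at least $1/2$.

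Let $b:\Et\to\R$ be $1$-Lipschitz. The \textsl{$b$-excess} of an arc $\alpha$ from $z$ to $z'$ is $L(\alpha)-b(z)+b(z')$. It is non-negative and additive under concatenation. A \textsl{$b$-ray} is a half-geodesic of zero excess. We need Busemann functions with a prescribed period, cf.\ \cite{Ban94}.

\begin{lem}\label{lem:bus}
\begin{enumerate}[\rm(a)]
\item For each $\lambda\in[-\ell,\ell]$ there is a $1$-Lipschitz function $b_\lambda$ with $b_\lambda(0)=0$ and $b_\lambda\circ T=b_\lambda-\lambda$, such that a $b_\lambda$-ray starts at every point. If $\ell>0$, we may take $b_{\pm\ell}$ to be a locally uniform limit of functions $b_{\pm\lambda_i}$ with $\lambda_i\uparrow\ell$.
\item Let $b$ be $1$-Lipschitz with $|b\circ T-b|\le\lambda$. Assume that $\lambda<\ell$, or that $\lambda=\ell$ and $\ell$ is not attained. Then every half-geodesic of finite $b$-excess has proper projection to $E$.
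\end{enumerate}
\end{lem}

\begin{proof}
(a) If $|\lambda|<\ell$ or $\lambda=0$, put $f_q(z)=\min_{j\in\Z}\big(d(z,T^jq)-\lambda j\big)$. The minimum exists by \eqref{eq:loop}, or by properness of $d$ when $\lambda=0$. We have $f_q\circ T=f_q-\lambda$, and a shortest path from $z$ to the optimal $T^jq$ has zero excess. Let the projection of $q$ diverge, and take a subsequential limit of $f_q-f_q(0)$ and of these paths. For $\lambda=\pm\ell$, take a further limit.

(b) Suppose that the projection converges to a point along times $s_i$ with $s_{i+1}-s_i\ge2$. The arc between $s_i$ and $s_{i+1}$ closes up, with an error $o(1)$, to a loop of some winding number $w_i$. Its excess is at least $s_{i+1}-s_i-\lambda|w_i|-o(1)$. By \eqref{eq:loop} or \eqref{eq:strict}, this is bounded away from zero. So the total excess is infinite.
\end{proof}

\subsection{Chains}
\begin{defi}
Let $m\in\{1,2\}$ and $p,q\in\Et$. A \textsl{chain} from $p$ to $q$ is a sequence of rectifiable arcs $u=(\alpha_0,\chi_1,\alpha_1,\dots,\chi_m,\alpha_m)$, together with \textsl{junctions} $x_i,y_i\in\ct=\R$, as follows. The \textsl{outer arcs} $\alpha_i$ lie in $\Et$ and go from $y_i$ to $x_{i+1}$, where $y_0=p$ and $x_{m+1}=q$. The \textsl{chords} $\chi_i$ lie in $\overline D$ and go from $c(x_i)$ to $c(y_i)$. We write
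\[
e_i=L(\chi_i),\qquad\Theta_i=y_i-x_i,
\]
and $L(u)$ for the total length.
\end{defi}

A chain projects to a curve in $S$. We topologize chains by uniform convergence of the constant-speed parametrizations of the arcs, together with convergence of their lengths and of the junctions. The following deformation is constructed in Appendix \ref{app}.

\begin{prop}\label{prop:Psi}
There are $r\in(0,1/100)$ and a continuous map $\Psi$ on chains, which keeps $p$ and $q$ fixed and satisfies $\drop(u):=L(u)-L(\Psi u)\ge0$, with the following properties. Call a chord \textsl{short} if its length is at most $30r$.
\begin{enumerate}[\rm(a)]
\item Each junction moves by at most $3r$. An outer arc that lies in the closed strip between $\ct$ and a properly embedded geodesic line of $\Et$ remains there.
\item If $\chi_i$ is short, then $\Theta_i$ is within $30r$ of an integer. Under $\Psi$ the chord stays short and this integer does not change.
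\item Let $u_n$ be chains with $\drop(u_n)\to0$, whose chords have bounded length and are not short, and whose outer arcs have length at least $1$. Then the displacements of the junctions tend to zero. Parametrized by arclength from a given junction, the projected curves subconverge locally uniformly to a unit-speed geodesic.
\item Given $\mu\in(0,1)$ and $C_0$, there are $\delta_0>0$ and $C_*$ with the following property. Let $u$ have $e_i\le C_0$ and $|\Theta_i|\le1$, and let $v=\Psi^ku$ for some $k\geq 0$. If $L(u)-L(v)\le C_0$, $\drop(v)\le\delta_0$, and the $i$-th chord of $v$ is not short, then
\[
|\Theta_i(v)|\le e_i(v)/\mu+C_*.
\]
\end{enumerate}
\end{prop}

Our sweepouts use the Euclidean segments $\chi^\theta$ from $c(0)$ to $c(\theta)$, for $\theta\in[0,1]$. These are constant for $\theta=0$ and $\theta=1$.

\section{The answer to Bangert's question}\label{sec:bangert}

We show that \eqref{eq:H} is contradictory, whether or not $\ell$ is attained. This proves Theorem \ref{thm:bangert}.

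\subsection{The infimum is attained}
Let $c'$ be a non-contractible loop of length $\ell$ in $E$. It is a simple closed geodesic, equal to $c$ or disjoint from it. By \eqref{eq:loop} its lift $\ct'$ is a minimizing line. We parametrize it so that $T\ct'(t)=\ct'(t+\ell)$, and call the direction of decreasing $t$ \textsl{left}. Let $H\subset\Et$ be the closed half-plane beyond $\ct'$.

\begin{lem}\label{lem:barrier}
There are $\lambda\in(0,\ell)$ and a properly embedded geodesic line $\beta$ in the interior of $H$ with the following properties. The half $\beta|_{[0,\infty)}$ is a $b_\lambda$-ray. In the closed strip $W$ between $\ct$ and $\beta$, a compact arc $\tau$ from $\ct$ to $\beta(0)$ separates $\beta((0,\infty))$ from the part of $\ct$ to the left of $\tau$.
\end{lem}

\begin{proof}
Let $b=b_\ell=\lim b_{\lambda_i}$. It decreases at unit rate along $\ct'$. Define
\[
a(z)=\lim_{t\to\infty}\big(d(z,\ct'(-t))-b(\ct'(-t))\big),\qquad P=a+b.
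\]
Then $P\ge0$, and $P=0$ on $\ct'$. Limits of shortest paths from $z$ to $\ct'(-t)$ are $a$-rays.

Suppose $P(z)=0$. Let $z'$ be at distance $s'$ along an $a$-ray from $z$, and let $z''$ be at distance $s''$ along a $b$-ray from $z$. Then
\[
0\le P(z'')\le a(z')+d(z',z'')+b(z'')=d(z',z'')-s'-s''.
\]
So the two rays form a minimizing line, and $P$ vanishes on it. It follows that the direction $X(z)$ of the $b$-ray is unique and is continuous on $\{P=0\}$. The geodesic tangent to $X(z)$ is everywhere tangent to $X$. On $\ct'$, the field $X$ is tangent to $\ct'$.

Suppose that $P\equiv0$ on $H$. A geodesic entering $H$ transversally is then never parallel to $X$ while it is in $H$. So its component normal to $X$ keeps its sign, and it cannot return to $\ct'$. This gives an open set of non-recurrent vectors, which is impossible.

Hence $P(z_0)>0$ for some $z_0\in H$. Let $\tau_0$ be a shortest segment from $z_0$ to $\ct'$, and let $z_i$ minimize $a+b_{\lambda_i}$ on $\tau_0$. Along a subsequence $z_i\to z_\infty$, where $P(z_\infty)=0$. In particular $z_i\ne z_0$ for large $i$. Let $u_i$ be a limit of initial directions of shortest paths from $z_i$ to $\ct'(-t)$, and let $v_i$ be the direction of a $b_{\lambda_i}$-ray at $z_i$. Then $v_i\to X(z_\infty)$ and $u_i\to-X(z_\infty)$. The vector $X(z_\infty)$ is transverse to $\tau_0$, since otherwise $P$ would vanish at $z_0$. So $u_i$ and $v_i$ point to opposite sides of $\tau_0$ for large $i$. Fix such an $i$.

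The $b_{\lambda_i}$-ray has proper projection by Lemma \ref{lem:bus}, and it cannot meet the minimizing line $\ct'$ twice. So it lies in the interior of $H$, except possibly for its initial point, and is not tangent to $\ct'$. Near $z_i$, the function $a+b_{\lambda_i}$ is touched from above by a smooth function with gradient $-(u_i+v_i)$, namely the sum of the distances to two nearby points on the two rays, plus a constant.

If $z_i$ were on $\ct'$, then $u_i$ would be tangent to $\ct'$ and $v_i$ would point strictly into $H$. Moving along $\tau_0$, which is normal to $\ct'$, would then decrease $a+b_{\lambda_i}$. So $z_i$ is an interior point of $\tau_0$, and $u_i+v_i$ is normal to $\tau_0$. As $u_i$ and $v_i$ are unit vectors pointing to opposite sides, $u_i=-v_i$.

Let $\beta$ be the geodesic with $\dot\beta(0)=v_i$, and set $\lambda=\lambda_i$. Both halves of $\beta$ are rays from $z_i$, so $\beta$ is properly embedded. The backward half is a limit of paths in $H$, so it too avoids $\ct'$. The part $\tau_1$ of $\tau_0$ between $z_i$ and $\ct'$ meets $\beta$ only at $z_i$.

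A shortest path from $z_i$ to $\ct'(-t)$ bounds, with $\tau_1$ and $\ct'$, a compact triangle on the left of $\tau_1$. The forward half of $\beta$ cannot start into this triangle, because it could not leave it. Letting $t\to\infty$, we see that $u_i$ points to the left of $\tau_1$ and $v_i$ to the right. We obtain $\tau$ by prolonging $\tau_1$ to $\ct$.
\end{proof}

Denote these objects by $\lambda^+,\beta^+,W^+,\tau^+$. Exchanging left and right gives $\lambda^-,\beta^-,W^-,\tau^-$, where $\beta^-|_{[0,\infty)}$ is a $b_{-\lambda^-}$-ray. Put $\lambda=\max\lambda^\pm<\ell$, and fix $\mu\in(\lambda,1)$.

\begin{prop}\label{prop:attained}
If $\ell$ is attained, \eqref{eq:H} is false.
\end{prop}

\begin{proof}
Let $N$ and $t$ be large integers. Constants are independent of both, unless we say otherwise. We use chains with one chord, with
\[
p=T^{-N}\beta^-(t),\quad q=T^N\beta^+(t),\quad\alpha_0\subset T^{-N}W^-,\quad\alpha_1\subset T^NW^+.
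\]
This class is invariant under $\Psi$. We omit the index from $x,y,e,\Theta$.

The $b_{\lambda^+}$-excess of $\alpha_1$ satisfies
\begin{equation}\label{eq:exc1}
L(\alpha_1)=\exc(\alpha_1)+t+\lambda^+(N-y)+O(1).
\end{equation}
If $y\le N-C$, then $\alpha_1$ must meet $T^N\tau^+$, and \eqref{eq:loop} gives $L(\alpha_1)\ge\ell(N-y)+t-C$. So for every $y$,
\[
L(\alpha_1)\ge t+\ell(N-y)+(\ell-\lambda)(y-N)_+-C.
\]
Add the corresponding bound for $\alpha_0$. With $L_0=2t+2N\ell$, we get
\begin{equation}\label{eq:low1}
L(u)\ge L_0+e-\ell\Theta+(\ell-\lambda)\big[(y-N)_++(-N-x)_+\big]-C.
\end{equation}

Define $u_\theta$, for $\theta\in[0,1]$, by $x=0$, $y=\theta$ and $\chi=\chi^\theta$, with the following outer arcs. The arc $\alpha_1$ returns along $\ct$ to $0$, moves to $\ct'$, follows $\ct'$ for $N$ periods, goes to $T^N\beta^+(0)$ along a path of bounded length, and follows $T^N\beta^+$. The arc $\alpha_0$ is defined symmetrically. Then $L(u_\theta)\le L_0+C$.

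By Proposition \ref{prop:Psi}(b) and the intermediate value theorem, there is $\theta$ with $\Theta(\Psi^tu_\theta)=1/2$. None of the chords along this orbit is short. By \eqref{eq:low1}, the orbit loses at most a constant $C_0$ of length. So one of its members $v_t$ has $\drop(v_t)\le C_0/t$. By Proposition \ref{prop:Psi}(d), for large $t$ it satisfies
\begin{equation}\label{eq:theta}
|\Theta|\le e/\mu+C_*,
\end{equation}
with $C_*$ independent of $N$ and $t$.

The bracket in \eqref{eq:low1} is at least $\Theta-2N$. Hence $e\le\lambda\Theta+2N(\ell-\lambda)+C$. Since $\lambda<\mu$, this and \eqref{eq:theta} bound $e$ and $\Theta$ in terms of $N$. Then \eqref{eq:low1} bounds $y$ from above and $x$ from below, so both are bounded. Finally \eqref{eq:exc1} and its analogue bound the excesses of $\alpha_1$ and of the reversed $\alpha_0$, again in terms of $N$ only.

Let $t\to\infty$. By Proposition \ref{prop:Psi}(c), a subsequence of the $v_t$ converges to a complete geodesic $\gamma_N$, made of a chord and two half-geodesics in $E$. These have finite excess, so $\gamma_N$ is escaping by Lemma \ref{lem:bus}(b). The limit values of $x,y,e$ satisfy \eqref{eq:theta}. Moreover, if $y<N-C$, the lift of the outgoing half that starts at $y$ meets $T^N\tau^+$. Indeed, the approximating arcs do so, and the bound on their excess bounds the time at which this happens. The same holds for the incoming half if $x>-N+C$.

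By \eqref{eq:H}, only finitely many chords and half-geodesics can occur as $N$ varies. So $e$ is bounded independently of $N$, and by \eqref{eq:theta} so is $\Theta$. Each of the half-geodesics is proper, so its lift starting in $[0,1)$ meets only finitely many translates of $\tau^\pm$. Thus $y\ge N-C$ and $x\le-N+C$. This gives $\Theta\ge2N-C$, a contradiction for large $N$.
\end{proof}

\subsection{The infimum is not attained}
Now $\ell<1$, and we fix $\mu\in(\ell,1)$. We use chains with two chords. We let $\exc(\alpha_2)$ be the $b_\ell$-excess of $\alpha_2$, and $\exc(\alpha_0)$ the $b_{-\ell}$-excess of the reversed $\alpha_0$. We also set $\exc(\alpha_1)=L(\alpha_1)-d(y_1,x_2)$.

\begin{lem}\label{lem:far}
For each $z\in\Et$, we have $|d(Tz,x)-d(z,x)|\le\ell+o(1)$ as $x\to\pm\infty$ in $\ct$.
\end{lem}

\begin{proof}
Winding around an almost shortest loop gives $d(z,x)\le\ell|x|+o(|x|)$. By the second inequality in \eqref{eq:strict}, the projections of the shortest paths from $z$ to $x$ are eventually not contained in any given compact set. So they cross a given simple non-contractible loop of length less than $\ell+\eps$. Inserting this loop, in either direction, gives $d(T^{\pm1}z,x)\le d(z,x)+\ell+\eps$. Apply this to $z$ and to $Tz$.
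\end{proof}

By \eqref{eq:H}, we can fix a point $c(x_*)$ that lies on no escaping geodesic. The next lemma says that moving a junction past it costs a definite amount of length.

\begin{lem}\label{lem:wall}
For every $M$ there are $\delta_1>0$ and $w_1$ with the following property. Let $u$ be a chain with $30r<e_i\le M$ and $\exc(\alpha_i)\le M$ for all $i$. Suppose that $x_2-y_1$, $L(\alpha_0)$ and $L(\alpha_2)$ are at least $w_1$, and that $\drop(u)\le\delta_1$. Then each junction of $u$ lies in the same component of $\R\setminus(x_*+\Z)$ as its image under $\Psi$.
\end{lem}

\begin{proof}
Otherwise Proposition \ref{prop:Psi}(c) yields a complete geodesic through $c(x_*)$, which is the limit of one of the chords and of the two adjacent outer arcs. An end that comes from $\alpha_0$ or $\alpha_2$ has finite excess with respect to $b_{\mp\ell}$.

Consider an end that comes from $\alpha_1$, say from its initial part. Translate so that $y_1\in[0,1]$. The functions $d(\cdot,x_2)-d(y_1,x_2)$ subconverge to a function $b$, and $|b\circ T-b|\le\ell$ by Lemma \ref{lem:far}. The end has $b$-excess at most $M$. So the geodesic is escaping, by Lemma \ref{lem:bus}(b). This contradicts the choice of $x_*$.
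\end{proof}

\begin{prop}\label{prop:notattained}
If $\ell$ is not attained, \eqref{eq:H} is false.
\end{prop}

\begin{proof}
For a positive integer $w$ let $m(w)=d(0,w)$. Then $m(w)\to\infty$, and $m(w)-\ell w\ge0$ by \eqref{eq:loop}. So there are arbitrarily large $w$ with
\[
m(v)-\ell v\ge m(w)-\ell w-1\qquad\text{for all }v\ge w.
\]
We only use such $w$. By Lemma \ref{lem:far}, $m(v+1)-m(v)\le\ell+o(1)$. Hence, for any given $R$ and all sufficiently large such $w$,
\begin{equation}\label{eq:mid}
d(y,x)\ge m(w)+\ell(x-y-w)-4\qquad\text{if }x-y\ge w-2R-1.
\end{equation}

Let $t$ be a large integer. Let $p$ be at distance $t$ along a $b_{-\ell}$-ray from $0$, and let $q$ be at distance $t$ along a $b_\ell$-ray from $w$. Put $L_0=2t+m(w)$. For $\theta\in[0,1]^2$ define $u_\theta$ by
\[
x_1=0,\quad y_1=\theta_1,\quad x_2=w,\quad y_2=w+\theta_2,\quad\chi_i=\chi^{\theta_i}.
\]
Its outer arcs are the two rays and a shortest path from $0$ to $w$. The last two of these arcs are preceded by the segments of $\ct$ from $y_1$ to $0$ and from $y_2$ to $w$.

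For any chain from $p$ to $q$,
\[
L(\alpha_0)=\exc(\alpha_0)+t+\ell x_1+O(1),\qquad
L(\alpha_2)=\exc(\alpha_2)+t+\ell(w-y_2)+O(1).
\]
So there is $C_1$, independent of $R,w,t$, with the following properties. We have $L(u_\theta)\le L_0+C_1$ and $L(\chi^{\theta_i})\le C_1$. Whenever \eqref{eq:mid} applies to $(y_1,x_2)$,
\begin{equation}\label{eq:low2}
L(u)\ge L_0+\sum_i\exc(\alpha_i)+e_1+e_2-\ell(\Theta_1+\Theta_2)-C_1.
\end{equation}

We now fix the constants, in this order. Let $C_0=2C_1+4$, and take $\delta_0,C_*$ from Proposition \ref{prop:Psi}(d). Let $M=(2C_1+2C_*)/(1-\ell/\mu)$. Take $\delta_1\le\delta_0$ and $w_1$ from Lemma \ref{lem:wall}, and put $R=2C_0/\delta_1+2$. Then take $w\ge w_1+2R+1$ so large that \eqref{eq:mid} holds. Finally, take $t$ large.

\medskip
\textbf{Key claim 3:} let $u^j=\Psi^ju_\theta$. Suppose that the chords of $u^k$ are not short and that $L(u^0)-L(u^{k-1})\le C_0$. Then for $j\le k$ each junction of $u^j$ is within $R$ of its initial position. Moreover, if $j<k$ and $\drop(u^j)\le\delta_1$, the excesses and chord lengths of $u^j$ are at most $M$.

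We argue by induction on $j$. As long as the junctions are within $R$ of their initial positions, \eqref{eq:low2} holds, and $x_2-y_1$, $L(\alpha_0)$ and $L(\alpha_2)$ are at least $w_1$. If also $\drop(u^j)\le\delta_1$, then \eqref{eq:low2} and Proposition \ref{prop:Psi}(d) give
\[
\sum_i\exc(\alpha_i)+(1-\ell/\mu)(e_1+e_2)\le2C_1+2C_*.
\]
So Lemma \ref{lem:wall} applies to this step. During a run of consecutive steps of this kind, each junction therefore moves by less than $1$. Before the last step there are at most $C_0/\delta_1$ other steps. Each of these, and the last one, moves a junction by at most $3r<1$. The total displacement is thus at most $R$, and the claim follows.

\medskip
Extend $L(\Psi^ju_\theta)$ and $\Theta_i(\Psi^ju_\theta)$ by linear interpolation to functions $L(s,\theta)$ and $\Theta_i(s,\theta)$ of $s\in[0,t]$. The function $L(s,\theta)-s/t$ is strictly decreasing in $s$. Let $s(\theta)$ be the time at which it equals $L_0-C_1-4$, or $s(\theta)=t$ if there is no such time. The initial value is larger than this level, by \eqref{eq:low2}, so $s(\theta)$ is positive and continuous.

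By Proposition \ref{prop:Psi}(b), $\Theta_i(s(\theta),\theta)$ is less than $1/2$ where $\theta_i=0$, and greater than $1/2$ where $\theta_i=1$. By the Poincar\'e--Miranda theorem there is $\theta$ with
\[
\Theta_1(s(\theta),\theta)=\Theta_2(s(\theta),\theta)=\tfrac12 .
\]
Let $k=\lceil s(\theta)\rceil$. Then $|\Theta_i(u^k)-1/2|\le6r$, so the chords of $u^k$ are not short. Also $L(u^0)-L(u^{k-1})\le C_0$. By Key claim 3 we may apply \eqref{eq:low2} to $u^k$, and we get $L(u^k)\ge L_0-C_1-2$. If $s(\theta)<t$, we would have instead $L(u^k)\le L_0-C_1-3$. Hence $k=t$.

Some member $v_t$ of this orbit therefore has $\drop(v_t)\le C_0/(t-1)$. For large $t$, Key claim 3 bounds its junctions, its chords and its excesses independently of $t$. Let $t\to\infty$ with $w$ fixed. By Proposition \ref{prop:Psi}(c), a subsequence converges to a complete geodesic, which is escaping by Lemma \ref{lem:bus}(b). It meets $c$ at two times that differ by at least $d(y_1,x_2)\ge m(w)-2R-5$.

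Since $R$ does not depend on $w$, this difference can be made arbitrarily large. But the finitely many escaping geodesics meet $c$ only during bounded intervals of time. This is a contradiction.
\end{proof}

\appendix

\section{Shortening chains}\label{app}

We prove Proposition \ref{prop:Psi}. Fix $r<1/100$ so small that the following hold near $\overline D$. Balls of radius at most $100r$ are strongly convex, and meet $c$ in a connected set. On them, squared distances are uniformly strictly convex along geodesics. For a geodesic $\gamma$ in $\overline D\subset\C$, the vector $\gamma(s+r)-\gamma(s)$ makes an acute angle with $\dot\gamma(s)$.

\subsection{Definition of $\Psi$}
Let $0=s_0<s_1<\dots$ be a divergent sequence, and let an arc be parametrized by arclength from one of its ends. \textsl{Birkhoff's operation} \cite{Bir17} has two halves. It first replaces the pieces between consecutive $s_k$ by geodesic segments, the last piece being possibly shorter. It then does the same for the pieces between the midpoints of consecutive segments.

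For chords we use $s_k=kr$. For outer arcs we start at a junction, and use one fixed sequence, chosen so that every arc of length $s_{k+2}-s_k$ within distance $s_{k+2}$ of $c$ lies well inside a strongly convex ball.

The map $\Psi$ consists of three stages.
\begin{enumerate}
\item Apply Birkhoff's operation to each chord, to $\alpha_0$ and to $\alpha_m$. If $m=2$, apply it to $\alpha_1$ twice, once from each end.
\item Replace the initial piece of length $\min\{e_i,30r\}$ of each chord by a geodesic segment.
\item Treat the junctions one after another. At a junction $\xi$, let $\rho$ be the minimum of $r$ and the lengths of the two adjacent arcs. Let $z,z'$ be the points at arclength $\rho$ from the junction on the outer arc and on the chord. Move $\xi$ to the minimizer $\xi'$ of the strictly convex function
\[
\varphi(x)=\operatorname{dist}(z,c(x))^2+\operatorname{dist}(z',c(x))^2,\qquad|x-\xi|\le3r.
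\]
Join $c(\xi')$ to $z$ and to $z'$ by geodesic segments.
\end{enumerate}
Each operation is continuous and does not increase length. In the third stage this is because the two new segments have total length at most $\sqrt{2\varphi(\xi')}\le\sqrt{2\varphi(\xi)}\le2\rho$. Together with the uniform convexity of $\varphi$, the same computation gives
\begin{equation}\label{eq:move}
|\xi'-\xi|^2\le C\drop(u).
\end{equation}
If a small arc lies in a closed region bounded by geodesics, so does the geodesic segment that joins its ends. Hence chords stay in $\overline D$, outer arcs stay in $\Et$, and (a) holds.

\subsection{Proof of (b) and (c)}
After the second stage, a short chord is a subarc of $c$. In the third stage we then have, say, $z'=c(\xi+\rho)$, while $z$ lies in the convex ball of radius $\rho$ about $c(\xi)$. It follows that $\varphi'(\xi)\le0\le\varphi'(\xi+\rho)$. So the junction moves along the chord and shortens it. This proves (b).

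In (c), the junctions move by $o(1)$ by \eqref{eq:move}. Each replacement saves a length $o(1)$, and hence changes the curve by $o(1)$ at bounded arclength from the junctions. The first half of Birkhoff's operation shows that the limit arcs are broken geodesics of unit speed. The second half shows that they have no corners.

At a junction, the limit satisfies $\varphi'(\xi)=0$. So the unit vectors pointing into the two adjacent arcs have opposite components along $c$. They point to opposite closed sides of $c$, and are therefore opposite. This proves (c).

\subsection{Proof of (d)}
We omit the index $i$. By (b), none of the chords of $u,\Psi u,\dots,v$ is short. For a chord $\chi$ parametrized by arclength, consider the \textsl{secant path}
\[
\sigma(s)=\chi(s+r)-\chi(s)\in\C,\qquad0\le s\le e-r.
\]
Let $B\subset\C$ be a disc about $0$, so small that $2B$ contains no difference of two points of $\overline D$ at $g$-distance at least $r/2$. Let $\omega$ be a smooth bounded $1$-form on $\C$ that equals $d\arg/2\pi$ outside $B$. Define
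\[
I=\Theta-\int_\sigma\omega .
\]
Since $\sigma$ is uniformly Lipschitz, a piece of $\chi$ of length $l$ contributes at most $Cl$ to the integral. In particular, $I(u)$ is bounded in terms of $C_0$. Call a step of $\Psi$ \textsl{good} if its drop is at most $\delta_0$, and \textsl{bad} otherwise. As $\delta_0\to0$, the subarcs of any fixed length of a chord at a good step become uniformly close to geodesics.

\textsl{A good step does not change the integer part of $I$.} At such a step $\sigma$ avoids $2B$. The vector $\sigma(0)$ points into the unit disc at $c(x)$, and $\sigma(e-r)$ points out of it at $c(y)$. Both are differences of points of the disc and have length bounded below. So they make angles with the circle that are bounded below. Thus, modulo $1$ and for some fixed $\nu>0$,
\[
\Big|\frac{\arg\sigma(0)}{2\pi}-x-\frac12\Big|\le\frac14-\nu,\qquad
\Big|\frac{\arg\sigma(e-r)}{2\pi}-y\Big|\le\frac14-\nu.
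\]
It follows that $\operatorname{dist}(I,\Z)\ge2\nu$. If $\delta_0$ is small, the old and new secant paths are uniformly close after a monotone reparametrization, and lie in the region where $\omega$ is closed. The two integrals then differ only by small contributions from the ends. By \eqref{eq:move}, $\Theta$ also changes little. So $I$ changes by less than $\nu$.

\textsl{Any step changes $I$ by at most $C(1+\drop)$.} The second and third stages alter only pieces of bounded length at the ends of the chord, and change $\Theta$ by at most $6r$. Consider Birkhoff's operation. At most $\drop/\delta_0$ of the replaced pieces lose more than $\delta_0$ of length. Discard a neighbourhood of bounded length of each of them, and of the two ends of the chord. Each discarded part contributes at most $C$ to the old and to the new integral. There remain at most $C(1+\drop)$ intervals. On each of these, the old and new chords are close to each other and locally close to geodesics. As before, the two integrals over such an interval differ by at most $1$, however long it is.

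Between $u$ and $v$ there are at most $C_0/\delta_0$ bad steps, and their drops add up to at most $C_0$. Each run of good steps changes $I$ by less than $1$. Therefore $|I(v)|\le C$.

Finally, apply Lemma \ref{lem:turn} with a constant in $(\mu,1)$. Along a geodesic, the winding of the secant and the turning of the tangent differ by at most $1$. So there is a length $b$ such that, if $\delta_0$ is small enough, each parameter interval of length $b$ contributes at most $b/\mu$ to $|\int_\sigma\omega|$ at a good step. We choose $\delta_0$ to meet this requirement as well. For the chord of $v$ we then have $|\int_\sigma\omega|\le e/\mu+C$, and hence $|\Theta|\le e/\mu+C_*$. \qed

\end{document}
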